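# Vojta's conjecture over function fields for varieties of maximal quasi-Albanese dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be the function field of a complex curve. We prove Vojta's conjecture, with counting function truncated at level one, for $S$-integral $K$-points on every variety that maps generically finitely to a semiabelian variety over $\overline K$. No isotriviality, trace or general position hypothesis is needed. The inequality holds for all algebraic points with an error linear in the discriminant, and it is uniform in families. It implies the geometric Lang–Vojta conjecture for these varieties, with a height bound linear in $2g-2+\#S$. The proof extends the differentiation-and-GCD method of Guo, Sun and Wang from tori to universal vector extensions.

## 1. Introduction

### 1.1 The conjectures

Let $K=\mathbb C(B)$, with $B$ a smooth projective curve. Let $V/K$ be smooth, projective and geometrically irreducible, and let $D+E$ be a reduced simple normal crossings (snc) divisor on $V$. Fix a projective model over $B$, and write $D,E$ also for the closures in it.

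A point $P\in V(\overline K)$ of degree $\delta$ gives a map $f$ to the model from the curve $C$ with function field $K(P)$. Put

$$h_{\mathcal L}(P)=\frac{\deg f^*\mathcal L}{\delta},\qquad N^{(1)}_E(P)=\frac{\#f^{-1}E}{\delta},\qquad d(P)=\frac{\max\{0,2g(C)-2\}}{\delta}.$$

Let $h$ be an ample height. Vojta's conjecture [Vo] predicts that, for $\varepsilon>0$ and $S\subset B$ finite, the $(D,S)$-integral points of $V(K)$ outside a proper closed subset satisfy

$$h_{K_V+D+E}(P)\le N^{(1)}_E(P)+\varepsilon h(P)+O(1).\tag{1}$$

See [GNSW, Conjecture 1] and [Ga2, Conjecture 1.9]. The geometric Lang–Vojta conjecture predicts that if $K_V+D$ is big, such points have height at most $c\max\{1,2g(B)-2+\#S\}$.

### 1.2 Previous results

For curves, Vojta's conjecture is a theorem of McQuillan and Yamanoi. In higher dimension, the best results I know for varieties mapping to semiabelian varieties are the following.

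* **Tori.** Guo, Nguyen, Sun and Wang [GNSW] proved (1) for toric varieties with $V\setminus D=\mathbb G_m^n$. They also proved Lang–Vojta for finite covers of $\mathbb G_m^n$, under a position hypothesis on the branch locus. This extends work on surfaces by Corvaja–Zannier [CZ1, CZ2] and Capuano–Turchet [CT].
* **Constant varieties.** Yamanoi [Ya2] treated projective varieties of maximal Albanese dimension defined over $\mathbb C$.
* **Covers of abelian varieties.** Xie–Yuan [XY] and Gao [Ga1] proved the geometric Bombieri–Lang conjecture for varieties finite over an abelian variety; see the survey [Xi]. Their theorem bounds heights over each fixed field $K$.
* **Abelian varieties.** Following Buium [Bu2], Gao [Ga2] proved (1) and the GCD inequality for $K$-rational points of abelian varieties in October 2026. He notes that he does not treat general algebraic points.

The preprint arXiv:2612.13015 reports an announcement by Alpöge, on 7 December 2026, of a proof of Vojta's conjecture. The consequence quoted there is over number fields. I have not seen the announcement or a proof, and nothing below uses it.

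### 1.3 New results

A variety over an algebraically closed field has *maximal quasi-Albanese dimension* if it admits a morphism to a semiabelian variety that is generically finite onto its image. For a map $f$ from a smooth connected projective curve $C$, put

$$\chi_D(f)=\max\{0,\ 2g(C)-2+\#f^{-1}D\}.$$

**Theorem 1.** *Let $p:X\to T$ be a surjective morphism of complex projective varieties, with $X$ smooth. Let $D+E$ be a reduced snc divisor on $X$. Assume that the geometric generic fibre of $X\setminus D\to T$ is irreducible and has maximal quasi-Albanese dimension. Let $\mathcal H$ and $\mathcal M$ be ample line bundles on $X$ and $T$.*

*For every $\varepsilon>0$ there are a constant $c$ and a proper closed subset $Z\subset X$ such that every $f:C\to X$ with $f(C)\not\subset Z$ satisfies*

$$\deg f^*(K_X+D+E)\le \#f^{-1}E+\varepsilon\deg f^*\mathcal H+c\big(\chi_D(f)+\deg (pf)^*\mathcal M\big).\tag{2}$$

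**Corollary 2 (Vojta's inequality).** *In §1.1, assume that $(V\setminus D)_{\overline K}$ has maximal quasi-Albanese dimension. For every $\varepsilon>0$ there is $c$ such that all $P\in V(\overline K)$ outside a proper closed subset satisfy*

$$h_{K_V+D+E}(P)\le N^{(1)}_E(P)+\varepsilon h(P)+c\big(1+d(P)+N^{(1)}_D(P)\big).$$

*In particular, (1) holds. Taking $D=0$, Vojta's conjecture holds for rational points on every smooth projective variety of maximal Albanese dimension over $K$.*

**Corollary 3 (Lang–Vojta, uniformly in families).** *In Theorem 1, suppose that $K_X+D$ is big on the generic fibre. Then there is $c$ such that every $f$ with image not in a certain proper closed subset satisfies*

$$\deg f^*\mathcal H\le c\big(\chi_D(f)+\deg(pf)^*\mathcal M\big).$$

*In particular, if $K_V+D$ is big in Corollary 2, then*

$$h(P)\le c\big(1+d(P)+N_D^{(1)}(P)\big)$$

*for all algebraic points outside a proper closed subset.*

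**Corollary 4 (GCD and abc for algebraic points).** *Let $A/K$ be an abelian variety, $W$ a closed subscheme of codimension at least two, and $E$ a reduced effective divisor. For every $\varepsilon>0$ there is $c$ such that all $P\in A(\overline K)$ outside a proper closed subset satisfy*

$$h_W(P)\le\varepsilon h(P)+c(1+d(P)),\qquad h_E(P)\le N_E^{(1)}(P)+\varepsilon h(P)+c(1+d(P)).$$

These results go beyond §1.2 in three ways. They allow arbitrary generically finite maps to arbitrary semiabelian varieties. They cover all algebraic points in the non-isotrivial case. Their dependence on the height of a varying fibre is linear.

The constant $c$ is ineffective, and I do not obtain Vojta's predicted coefficient $1+\varepsilon$ for $d(P)+N_D^{(1)}(P)$. That refinement would imply his conjecture for all varieties, because enlarging $D$ makes the quasi-Albanese dimension maximal.

### 1.4 The method

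The starting point is the idea of Guo, Sun and Wang [GSW], which goes back to [CZ1]. If $\mathbf u$ is a tuple of $S$-units and $\phi$ is a polynomial, then $\phi(\mathbf u)'=(D_{\mathbf u}\phi)(\mathbf u)$. The operator $D_{\mathbf u}$ depends on $\mathbf u$, but its coefficients have small height. Multiple zeros of $\phi(\mathbf u)$ are therefore controlled by a GCD estimate with small moving coefficients.

A non-isotrivial abelian variety carries no such operator, but its universal vector extension does. We lift a point to that extension so that the operator again has small coefficients (Proposition 7). Manin's theorem of the kernel shows that the operator has no invariant subvariety (Proposition 8). An auxiliary function gives a GCD estimate for any such operator (Lemma 5), and a Wronskian handles the remaining places (Proposition 9).

The argument in Proposition 8 follows the differential proofs of Mordell–Lang by Buium [Bu1] and Pillay–Ziegler [PZ]. Lemma 5 is in the spirit of Stepanov's method and of Yamanoi's jet argument [Ya1]. We keep track of small quantities with ultraproducts, as in the globally valued fields of Ben Yaacov and Hrushovski.

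## 2. Small functions

### 2.1 The fields

Fix an ultrafilter on a set of indices $i$. Limits and "almost all" refer to it. Let $C_i$ be smooth connected projective complex curves of genus $g_i$, and let $H_i>0$ satisfy $(g_i+1)/H_i\to0$.

Let ${}^*L$ be the ultraproduct of the fields $L_i=\mathbb C(C_i)$. For $x=(x_i)\in{}^*L$ put $h(x)=\lim \deg(x_i)/H_i$. Define the subfields

$$L=\{x:h(x)<\infty\},\qquad F=\{x:h(x)=0\}.$$

At any point, the pole order of a root of a monic polynomial is at most the largest pole order of a coefficient. Hence $F$ is algebraically closed in ${}^*L$.

Choose nonconstant $t_i\in L_i$ of degree $o(H_i)$; degree at most $g_i+1$ is possible. Write $x'=(dx_i/dt_i)$. The form $dt_i$ has $o(H_i)$ zeros and poles, counted with multiplicity. At each $v\in C_i$,

$$\operatorname{ord}_v x_i'\ge \operatorname{ord}_v x_i-1-\operatorname{ord}_v dt_i,\tag{3}$$

and $\operatorname{ord}_v x_i'\ge-\operatorname{ord}_v dt_i$ if $x_i$ is regular at $v$. So $L$ and $F$ are differential fields.

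Let $\Omega_i$ be a differential closure of $L_i$, and let $\Omega$ be their ultraproduct. It is differentially closed. Its field of constants is the ultrapower of $\mathbb C$, which lies in $F$. Let $\overline F$ be the algebraic closure of $F$ in $\Omega$.

A *set of places* is a family $\Sigma=(\Sigma_i)$ of subsets $\Sigma_i\subset C_i$. Put $|\Sigma|=\lim\#\Sigma_i/H_i$, and call $\Sigma$ *small* if $|\Sigma|=0$. A family of functions $\lambda_i:C_i\to\mathbb Z$ is *negligible* if $\sum_v|\lambda_i(v)|=o(H_i)$. Its support is then small. Define

$$\mathcal B(\Sigma)=\Big\{x\in L:\ \sum_{v\in\Sigma_i}\max\{0,-\operatorname{ord}_v x_i\}=o(H_i)\Big\}.$$

The preceding estimates give the following facts.

**(B1)** $\mathcal B(\Sigma)$ is a differential $F$-algebra, integrally closed in $L$. We have $\mathcal B(\Sigma\cup\Sigma')=\mathcal B(\Sigma)\cap\mathcal B(\Sigma')$. If $\Sigma$ consists of all places, then $\mathcal B(\Sigma)=F$.

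**(B2)** If $S$ is small, then $x^{(j)}/x\in\mathcal B(S)$ for all $x\in L^*$ and $j\ge0$.

For (B2), use (3) when $j=1$. In general, $x^{(j)}/x$ is a differential polynomial in $x'/x$.

**Finite extensions.** Let $\alpha\in\overline F$ have degree $e$ over $F$. For almost all $i$, the field $L_i(\alpha_i)$ defines a cover of $C_i$ of degree $e$. It is branched only over poles of the coefficients of the minimal polynomial and zeros of its discriminant. These form a small set, so the new genera are $o(H_i)$.

Replace $C_i$ by this cover and $H_i$ by $eH_i$. This preserves $h$, and sets of places keep their size under pullback. The new $F$ contains $\alpha$, and characteristic polynomials show that it is algebraic over the old one. We may thus assume that any finite collection of objects over $\overline F$ is defined over $F$, without changing $\overline F$ or $\Omega$.

### 2.2 Bounded points and heights

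Let $Y$ be an $F$-variety and $P\in Y(L)$. A *chart system* for $P$ on $\Sigma$ is a finite partition $\Sigma=\bigsqcup\Sigma_\alpha$, together with affine opens $Y_\alpha\ni P$, such that

$$\phi(P)\in\mathcal B(\Sigma_\alpha)\quad\text{for all }\phi\in F[Y_\alpha].$$

If one exists, we call $P$ *bounded on $\Sigma$*.

A chart system can be made subordinate to any open cover. Indeed, suppose $\sum a_j\phi_j=1$ in $F[Y_\alpha]$. Partition $\Sigma_\alpha$ according to which $\phi_j(P)$ has least order. On the $j$-th part, the poles of

$$1/\phi_j(P)=\sum_l a_l(P)\,\phi_l(P)/\phi_j(P)$$

are negligible, so we may use the chart $\{\phi_j\ne0\}$.

It follows that morphisms preserve boundedness. So do products, and restriction to a closed subvariety containing the point. If $Y$ is affine, boundedness means that all regular functions take values in $\mathcal B(\Sigma)$. A point of a projective variety is bounded on all places: partition according to the homogeneous coordinate of least order.

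Let $Y$ be projective and let $\Delta$ be a Cartier divisor whose support avoids $P$. Choose a chart system on all places, with local equations $r_\alpha$ for $\Delta$. Define $\lambda_\Delta(v)=\operatorname{ord}_v r_\alpha(P)$ on $\Sigma_\alpha$.

This is well defined up to a negligible function. Indeed, the ring of the intersection of two affine charts is generated by their two rings, and two local equations differ by a unit there. Put

$$h_\Delta(P)=\lim\frac1{H_i}\sum_{v\in C_i}\lambda_\Delta(v),\qquad N_\Delta^{(1)}(P)=\big|\{\lambda_\Delta>0\}\big|.$$

The height is additive, functorial, invariant under linear equivalence, and nonnegative for effective $\Delta$. For effective $\Delta$, the point $P$ is bounded in $Y\setminus\Delta$ on $\{\lambda_\Delta\le0\}$. If $Y$ and $\Delta$ are defined over $\mathbb C$ and $P$ is given by maps $f_i$, then $\lambda_\Delta$ records the multiplicities of $f_i^*\Delta$.

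We call $P$ *generic* if it lies in no proper closed $F$-subvariety. We then identify $F(Y)$ with a subfield of $L$ by evaluation at $P$.

## 3. A GCD estimate for differential rings

**Lemma 5.** *Let $R\subset\mathcal B(\Sigma)$ be a finitely generated $F$-algebra that is stable under differentiation. Suppose that $\mathfrak a=(\phi_1,\dots,\phi_s)\subset R$ is the unit ideal or has height at least two. Then the set $\Sigma'$ of common zeros of the $\phi_l$ in $\Sigma$ is small.*

*Proof.* An element $\sum a_l\phi_l$ of $\mathfrak a$ vanishes on $\Sigma'$ away from the poles of the $a_l$. Those poles form a small subset of $\Sigma$. This settles the case $\mathfrak a=R$, so assume $n=\dim R\ge2$.

Write $R=F[x_1,\dots,x_N]$, and let $R_m$ be the span of the monomials of degree at most $m$. There is $e\ge0$ such that differentiation maps $R_m$ into $R_{m+e}$ for all $m$. We have $\dim_F R_m\ge m^n/n!$, while the image of $R_m$ in $R/\mathfrak a$ has dimension $O(m^{n-2})$.

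Put

$$\mathfrak a_k=\{\psi\in R:\psi^{(j)}\in\mathfrak a\text{ for }0\le j<k\}.$$

By Leibniz's rule, $\mathfrak a_k$ is an ideal. The map $\psi\mapsto\psi^{(k)}\bmod\mathfrak a$ is $F$-linear on $\mathfrak a_k$, with kernel $\mathfrak a_{k+1}$. Thus $\mathfrak a_k\cap R_m$ has codimension $O(k(m+ek)^{n-2})$ in $R_m$.

Fix an integer $\kappa\ge1$ and take $k=\kappa m$. The codimension is then $O_\kappa(m^{n-1})$. So for large $m$ there is a nonzero $\psi\in\mathfrak a_{\kappa m}\cap R_m$.

Outside a small subset of $\Sigma'$, the function $t_i$ is a local coordinate and $\psi,\dots,\psi^{(\kappa m-1)}$ all vanish. Counting zeros of $\psi$ gives

$$\kappa m\,|\Sigma'|\le h(\psi)\le m\sum_j h(x_j).$$

Since $\kappa$ is arbitrary, $|\Sigma'|=0$. ∎

## 4. The derivation attached to a point

### 4.1 Universal vector extensions

Let $0\to\mathbb G_m^r\to G\to A\to0$ be a semiabelian variety over a differential field of characteristic zero. Let

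$$0\to\mathbb G_a^q\to\widetilde A\xrightarrow{\ \pi\ }A\to0$$

be the universal vector extension, and put $\widetilde G=G\times_A\widetilde A$. We use the following facts from [BP, §§2–3].

**(U1)** The groups $\widetilde A$ and $\widetilde G$ have no nonzero homomorphism to $\mathbb G_a$. In particular, no proper algebraic subgroup of $\widetilde A$ surjects onto $A$.

**(U2)** The derivation of the base field has a unique extension $\xi$ to $\mathcal O_{\widetilde G}$ that is compatible with the group law. For a point $y$ over a differential extension field, define $\ell(y)\in\operatorname{Lie}\widetilde G$ by

$$\phi(y)'=(\xi\phi)(y)+(\ell(y)\phi)(y),\tag{4}$$

where Lie algebra elements act as invariant vector fields. The logarithmic derivative $\ell$ is a group homomorphism. It commutes with homomorphisms between such groups. On $\mathbb G_m^r$ it is $u\mapsto(u_j'/u_j)_j$.

For $a\in\operatorname{Lie}\widetilde G$, put $\xi_a=\xi+a$. By (4), $\ell(y)=a$ exactly when evaluation at $y$ carries $\xi_a$ to differentiation. Since $\ell$ is additive, translation by $z$ carries $\xi_a$ to $\xi_{a+\ell(z)}$. On a torus, $\xi_{\ell(\mathbf u)}$ is precisely the operator $D_{\mathbf u}$ of [GSW].

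We also use the Manin–Coleman–Chai theorem of the kernel.

**(U3)** *Let $A$ be an abelian variety over $\overline{\mathbb C(t)}$ and let $x\in A(\overline{\mathbb C(t)})$. Suppose that $x$ lifts, over some differential extension, to a point $y$ of $\widetilde A$ with $\ell(y)=0$. Then $x$ is torsion modulo the constant points of the $\mathbb C$-trace. In particular, its Néron–Tate height is zero.*

See [BP, Corollary K.3]; the group $\pi(\ker\ell)$ is the Manin kernel. The general statement follows by isogeny from the traceless case and the immediate constant case.

**Lemma 6.** *Let $A/F$ be an abelian variety and $x\in A(L)$. If $x$ lifts to $y\in\widetilde A(\Omega)$ with $\ell(y)=0$, then $x\in A(F)$.*

*Proof.* Embed $A$ by a symmetric very ample line bundle. Spread out $A$, its embedding and $\widetilde A$ over a finitely generated subring of $F$. For almost all $i$ we obtain an embedded abelian variety $A_i/L_i$ and its universal vector extension.

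The compatibility of $\xi$ with the group law and the equation $\ell(y)=0$ amount to finitely many differential polynomial identities. They therefore hold for almost all $i$. By (U3), $\hat h(x_i)=0$.

Let $h_i$ be the projective height over $L_i$, measured as a degree on $C_i$. The usual Nullstellensatz proof of

$$|h_i(2z)-4h_i(z)|\le c_i\qquad(z\in A_i(L_i))$$

uses finitely many polynomial identities, which we can choose over $F$. It bounds $c_i$ by a fixed multiple of the sum of the degrees of their coefficients. Thus $c_i=o(H_i)$. Tate's telescoping sum gives $h_i(x_i)\le c_i/3$, so the coordinate ratios of $x$ lie in $F$. ∎

### 4.2 Small coefficients

For the rest of §4, let $G/F$ be as above. Let $Q\in G(L)$ be bounded on the complement of a small set $S_0$, and let $Q_A$ be its image in $A$.

**Proposition 7.** *The point $Q_A$ has a lift $\widetilde Q_A\in\widetilde A(L)$ that is bounded on all places. For $\widetilde Q=(Q,\widetilde Q_A)\in\widetilde G(L)$, the vector $a=\ell(\widetilde Q)$ is defined over $F$.*

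*Proof.* Choose a chart system $(A_\alpha,\Sigma_\alpha)$ for $Q_A$ on all places. Since $A_\alpha$ is affine, $\pi$ has a section $s_\alpha$ over it. Put

$$b_\alpha=s_\alpha(Q_A)-s_1(Q_A)\in L^q.$$

Choose points $v_i\in C_i$. Since $H^1(C_i,\mathcal O(2g_iv_i))=0$, we can prescribe principal parts up to a pole of order $2g_i$ at $v_i$. So there is $b=(b_i)$ such that each $b-b_\alpha$ is regular on $\Sigma_\alpha$, except for such a pole.

In each coordinate, $\deg b_i\le\sum_\alpha\deg b_{\alpha,i}+2g_i$. Hence $b\in L^q$ and $b-b_\alpha\in\mathcal B(\Sigma_\alpha)^q$. The point

$$\widetilde Q_A=s_1(Q_A)+b=s_\alpha(Q_A)+(b-b_\alpha)$$

is therefore bounded on all places.

Next, if $y\in\widetilde G(L)$ is bounded on $\Sigma$, then the coordinates of $\ell(y)$ lie in $\mathcal B(\Sigma)$. Indeed, on each chart, $\phi\mapsto\phi(y)'-(\xi\phi)(y)$ is an $F$-linear derivation with values in the corresponding ring $\mathcal B$, and the invariant vector fields form a frame. This applies to $\widetilde Q$ on the complement of $S_0$.

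On $S_0$, choose a chart system $(\widetilde A_\beta,S_\beta)$ for $\widetilde Q_A$ such that the $\mathbb G_m^r$-torsor $\widetilde G\to\widetilde A$ has a section $\sigma_\beta$ over each chart. Write $\widetilde Q=\sigma_\beta(\widetilde Q_A)+u$ with $u\in\mathbb G_m^r(L)$. Then

$$a=\ell\big(\sigma_\beta(\widetilde Q_A)\big)+(u_j'/u_j)_j$$

has coordinates in $\mathcal B(S_\beta)$, by the previous paragraph and (B2). By (B1), the coordinates of $a$ lie in $F$. ∎

### 4.3 No invariant subvarieties

Assume from now on that $Q$ is *nondegenerate*: its image in every nonzero quotient of $G_{\overline F}$ is not an $\overline F$-point. A differential ring is *simple* if its only differential ideals are zero and the whole ring.

**Proposition 8.** *Every $y\in\widetilde G(\Omega)$ with $\ell(y)=a$ is generic over $F$. Equivalently, the ring of every nonempty affine open of $\widetilde G$ is simple for $\xi_a$. In particular, $\widetilde Q$ and $Q$ are generic.*

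*Proof.* The ideal of such a point is differential. Conversely, every proper differential ideal vanishes at such a point, because $\Omega$ is differentially closed. This gives the equivalence, and shows that simplicity may be checked on one affine cover.

*Step 1: the statement for $\widetilde A$.* Let $\bar a=\ell(\widetilde Q_A)$, and take $y\in\widetilde A(\Omega)$ with $\ell(y)=\bar a$. Let $Y$ be the smallest closed $\overline F$-subvariety containing $y$. Let $N$ be its stabilizer in $\widetilde A_{\overline F}$, and put $A''=A_{\overline F}/\pi(N)$. We first show that the image $y''$ of $y$ lies in $A''(\overline F)$.

The ideal sheaf of $Y$ is stable under $\xi_{\bar a}$. Hence that of $Y_\Omega-y$ is stable under $\xi$. The maximal ideal $\mathfrak m$ at the origin is also $\xi$-stable. Thus

$$J_k=\mathcal O_{\widetilde A_{\overline F},0}/\mathfrak m^k$$

is a finite-dimensional differential module over $\overline F$, and the ideal of $Y_\Omega-y$ defines a differential submodule $I_k\subset J_k\otimes\Omega$.

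The module $J_k\otimes\Omega$ has a basis of horizontal vectors. Their coordinates generate a Picard–Vessiot extension $F_k/\overline F$, since $\Omega$ has no new constants. These fields increase with $k$. The reduced echelon basis of $I_k$ with respect to a horizontal basis has constant entries. Hence $I_k$ is defined over $F_k$.

Let $\sigma$ be a field automorphism of $\Omega$ fixing $F_\infty=\bigcup F_k$. It fixes every $I_k$. So the irreducible varieties $Y_\Omega-y$ and $Y_\Omega-\sigma y$ have the same formal germ at zero, and are equal. Thus $\sigma y-y\in N$ and $\sigma y''=y''$. Since $\Omega$ is algebraically closed of characteristic zero, $y''$ is defined over $F_\infty$, hence over some $F_k$.

By the torsor theorem [vdPS, Theorem 1.28], $F_k$ is the function field of an irreducible torsor under a linear algebraic group. Over $\overline F$ this is a rational variety. Every rational map from it to $A''$ is constant. Therefore $y''\in A''(\overline F)$.

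Let $Q''$ be the image of $Q$ in $A''$. The image of $\widetilde Q_A-y$ in $\widetilde{A''}$ lifts $Q''-y''$ and has logarithmic derivative zero. Lemma 6, applied after a finite extension, gives $Q''\in A''(\overline F)$. Nondegeneracy forces $A''=0$. By (U1), $N=\widetilde A$, so $Y=\widetilde A$.

*Step 2: the torus.* Cover $\widetilde A$ by affine opens over which $\widetilde G$ is trivial. Their preimages have rings $R[u_1^{\pm1},\dots,u_r^{\pm1}]$, where $R$ is simple by Step 1.

Translations by torsion points of $\mathbb G_m^r$ commute with $\xi_a$, since $\ell$ vanishes on them. Therefore $\xi_a$ preserves each weight space $Ru^m$, for $m\in\mathbb Z^r$.

We claim that $\xi_a$ kills no function $\tau=cu^m$ with $c\in F(\widetilde A)^*$ and $m\ne0$. Suppose it does. On each chart we then have

$$\xi_ac/c=-\xi_a(u^m)/u^m\in R.$$

The nonzero ideal $\{b\in R:bc\in R\}$ is consequently differential, so $c\in R$. Likewise $c^{-1}\in R$. Thus $\tau$ is a unit on all of $\widetilde G$.

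By Rosenlicht's theorem [Ro], a unit on a connected algebraic group is a scalar multiple of a character. This character is nontrivial because $m\neq0$, and it factors through $G$. Since $\tau(\widetilde Q)'=0$, its value at $Q$ lies in $F$. This contradicts nondegeneracy and proves the claim.

Now let $\mathfrak b$ be a nonzero differential ideal of $R[u^{\pm1}]$. In its extension to $F(\widetilde A)[u^{\pm1}]$, choose a nonzero element with the fewest terms. Normalize it to $1+\sum_{m\ne0}c_mu^m$. Its derivative has fewer terms, so it is zero. By the claim, all $c_m$ vanish. Hence $\mathfrak b\cap R\ne0$, and the simplicity of $R$ gives $1\in\mathfrak b$. ∎

We now identify $(F(\widetilde G),\xi_a)$ with a differential subfield of $L$.

### 4.4 Three estimates

**Proposition 9.** *Let $G_0\subset G$ be an affine open with $F[G_0]\subset\mathcal B(\Sigma)$.*

*(a) If $\phi_1,\dots,\phi_s\in F[G_0]$ define a subset of codimension at least two, their common zeros in $\Sigma$ form a small set.*

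*(b) If $\phi\in F[G_0]$ defines a reduced divisor, its multiple zeros in $\Sigma$ form a small set.*

*(c) For every small set $S$, every invariant vector field $\theta$ on $G$, and every $x\in F(G)^*$, we have $\theta x/x\in\mathcal B(S)$.*

*Proof.* The preimage $\widetilde G_0$ of $G_0$ is affine and is closed in $G_0\times\widetilde A$. By Proposition 7, its ring $R$ lies in $\mathcal B(\Sigma)$. It is stable under differentiation. Since $\widetilde G_0\to G_0$ is smooth, (a) follows from Lemma 5.

For (b), suppose that a height-one prime $\mathfrak p\subset R$ contains $\phi$ and $\phi'$. By reducedness, $\phi$ generates $\mathfrak pR_{\mathfrak p}$. Then $\mathfrak p$ is differential, contrary to Proposition 8. So Lemma 5 applies to $(\phi,\phi')$. Outside the zeros of $dt_i$, every multiple zero of $\phi$ is a common zero of $\phi$ and $\phi'$.

For (c), we first show that

$$F(\widetilde A)\subset\mathcal B(S).\tag{5}$$

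Take a chart system $(\widetilde A_\alpha,S_\alpha)$ for $\widetilde Q_A$ on $S$, and let $0\ne\phi\in F[\widetilde A_\alpha]$. Simplicity gives a relation $1=\sum_j b_j\phi^{(j)}$ with $b_j\in F[\widetilde A_\alpha]$. By (B2),

$$1/\phi=\sum_jb_j\,\phi^{(j)}/\phi\in\mathcal B(S_\alpha).$$

Thus $F(\widetilde A)\subset\mathcal B(S_\alpha)$ for every $\alpha$, which proves (5).

Lift $\theta$ to an invariant vector field on $\widetilde G$. Logarithmic derivatives turn quotients into differences, so it suffices to treat

$$x=y_1+\dots+y_k,\qquad y_l=c_lu^{m_l},$$

with $c_l\in F(\widetilde A)^*$ and distinct $m_l$. Both $\xi_a$ and $\theta$ preserve weights. Hence $y_l^{(j)}/y_l$ and $\theta y_l/y_l$ lie in $F(\widetilde A)$.

The $y_l$ are linearly independent over the constants, so their Wronskian is nonzero. We can therefore solve the system

$$\frac{x^{(j)}}x=\sum_l\frac{y_l^{(j)}}{y_l}\cdot\frac{y_l}x\qquad(0\le j<k)$$

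by inverting a matrix over $F(\widetilde A)$. By (5) and (B2), every $y_l/x$ lies in $\mathcal B(S)$. So does $\theta x/x=\sum_l(\theta y_l/y_l)(y_l/x)$. ∎

To extend (c) to covers of $G$, we need a known fact about valued differential fields; compare [ADH, Chapter 6].

**Lemma 10.** *Let $M'/M$ be a finite extension and $w$ a valuation of $M'$ with residue characteristic zero. If a derivation $\theta$ of $M$ satisfies $w(\theta x)\ge w(x)$ on $M$, its extension satisfies the same inequality on $M'$.*

*Proof.* Extend $w$ and $\theta$ to an algebraic closure, and let $M^{sh}$ be the strict henselization of $M$. Its valuation ring is a union of localizations of étale algebras over the valuation ring of $M$. It is therefore preserved by $\theta$. Every element of $M^{sh}$ is an element of $M$ times a unit, so the inequality holds on $M^{sh}$.

In residue characteristic zero, the degree $e$ of $M'M^{sh}/M^{sh}$ equals the index of the value groups. By Hensel's lemma, units are $e$-th powers. So the classes of values are represented by elements $\rho_1,\dots,\rho_e$ with $\rho_j^e\in M^{sh}$, and these form a basis. Each $\theta\rho_j/\rho_j=\theta(\rho_j^e)/(e\rho_j^e)$ is integral.

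For $x=\sum c_j\rho_j$ with $c_j\in M^{sh}$, the nonzero terms have distinct values. Hence $w(\theta x)\ge\min_jw(c_j\rho_j)=w(x)$. ∎

## 5. Vojta's inequality over the field of small functions

**Theorem 11.** *Let $Y/F$ be smooth, projective and geometrically irreducible, with a reduced snc divisor $D+E$. Suppose that $U=Y\setminus D$ has maximal quasi-Albanese dimension over $\overline F$. If $P\in Y(L)$ is generic and $N_D^{(1)}(P)=0$, then*

$$h_{K_Y+D+E}(P)\le N_E^{(1)}(P).$$

*Proof.* We may assume $n=\dim Y\ge1$. Choose a morphism $\varphi:U_{\overline F}\to G$ to a semiabelian variety, generically finite onto its image, with $\dim G$ minimal. After a finite extension, it is defined over $F$ and the torus of $G$ is split.

The point $Q=\varphi(P)$ is bounded outside the small set $S_0=\{\lambda_D>0\}$. It is also nondegenerate. Otherwise $\varphi(U)$ would lie in a translate of a proper semiabelian subvariety, contrary to minimality. By Proposition 8, $Q$ is generic. So $\varphi$ is dominant and $F(Y)/F(G)$ is finite.

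Choose a basis $\theta_1,\dots,\theta_n$ of invariant vector fields on $G$, and extend them to $F(Y)$. Let $\omega$ be the pullback of the dual invariant $n$-form, and put

$$\Theta=\operatorname{div}\omega+D+E\ \sim\ K_Y+D+E.$$

On $U$, the divisor $\operatorname{div}\omega$ is the ramification divisor of $\varphi$.

*Step 1: outside a small set, $\lambda_\Theta=\lambda_E\le1$.* Choose a reduced divisor $\Delta\subset G$ containing the images of the ramification divisor and of $E\cap U$. On the complement of $S_0$, choose a chart system $(U_\alpha,\Sigma_\alpha)$ for $P$ in $U$. Refine it so that $\varphi(U_\alpha)$ lies in an affine open $G_\alpha$ where $\Delta$ has an equation $\phi$, and so that all components of $\Theta$ are principal on $U_\alpha$.

We work on one $\Sigma_\alpha$. If $x$ divides $y$ in $F[U_\alpha]$, then $\operatorname{ord}_vx\le\operatorname{ord}_vy$ outside a small subset. By Proposition 9(b), $\operatorname{ord}_v\phi\le1$ outside a small subset. The equation of $E$ divides $\phi$, so $\lambda_E\le1$ outside a small subset.

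Let $\Gamma$ be a component of the ramification divisor, with equation $\rho$ on $U_\alpha$. There are two cases.

* If $\varphi(\Gamma)$ has codimension at least two, then $\rho$ divides the generators of the ideal of its closure in $G_\alpha$. By Proposition 9(a), the zeros of $\rho$ in $\Sigma_\alpha$ form a small set.
* Otherwise, $\Gamma$ dominates a component of $\Delta$ with ramification index at least two. Then $\rho^2$ divides $\phi$, and the zeros of $\rho$ in $\Sigma_\alpha$ again form a small set.

Thus there is a small set $S\supset S_0$ outside which $\lambda_\Theta=\lambda_E\le1$. The places outside $S$ contribute at most $N_E^{(1)}(P)$ to $h_\Theta(P)$.

*Step 2: the places in $S$ contribute at most zero.* By (B1), the ring $\mathcal B(S)\cap F(Y)$ is integrally closed in $F(Y)$. It is therefore the intersection of the valuation rings of $F(Y)$ that contain it. Apply Proposition 9(c) and Lemma 10 to each of these valuations. We obtain

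$$\theta_jx/x\in\mathcal B(S)\qquad\text{for all }x\in F(Y)^*.\tag{6}$$

Zariski locally on $Y$, the bundle $\Omega_Y^n(\log(D+E))$ has a generator of the form

$$\eta=\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_n}{x_n}.$$

To see this, take local parameters $z_k$ adapted to $D+E$. Use $x_k=z_k$ for those defining its components, and $x_k=1+z_k$ for the others.

Write $\omega=s\eta$. Then $s$ is a local equation of $\Theta$. Evaluating on $\theta_1,\dots,\theta_n$ and using (6) gives

$$1/s=\det(\theta_jx_k/x_k)\in\mathcal B(S).$$

So the positive part of $\lambda_\Theta$ on $S$ is negligible. Together with Step 1, this proves the theorem. ∎

## 6. Proof of Theorem 1

We first prove (2) with $\chi_D(f)$ replaced by $g(C)+1+\#f^{-1}D$. Suppose that this fails for some $\varepsilon>0$.

**A generic counterexample.** Index by the pairs $i=(Z,c)$, where $c\in\mathbb N$ and $Z$ is a proper closed subset containing $D\cup E$. These pairs form a directed set. Choose an ultrafilter containing all its tails.

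For each $i$, choose a counterexample $f_i:C_i\to X$ with image not in $Z$, and put $H_i=\deg f_i^*\mathcal H$. The left side of (2) is $O(H_i)$. Hence $H_i>0$ and

$$g_i+1+\#f_i^{-1}D+\deg(pf_i)^*\mathcal M=o(H_i).$$

We are in the setting of §2. The maps $f_i$ define a point $P\in X(L)$ that lies in no proper closed subvariety defined over $\mathbb C$. It satisfies

$$p(P)\in T(F),\qquad N_D^{(1)}(P)=0,\qquad h_{K_X+D+E}(P)\ge N_E^{(1)}(P)+\varepsilon.\tag{7}$$

**Its locus over $F$.** Let $Y_0\subset X_F$ be the smallest closed $F$-subvariety containing $P$. It is geometrically irreducible because $F$ is algebraically closed in $L$. It lies in the fibre over $p(P)$, which is a base change of the generic fibre of $p$.

The given map to a semiabelian variety is defined over $\overline{\mathbb C(T)}$. It is quasi-finite at $P$, since $P$ is generic over $\mathbb C$. Thus $Y_0\setminus D$ has maximal quasi-Albanese dimension over $\overline F$.

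Choose a projective resolution $Y\to Y_0$ such that the preimage of $D\cup E$ under $\mu:Y\to X$ is an snc divisor $D'+E'$. Here $D'$ is the reduced preimage of $D$, and $E'$ consists of the remaining components. The point $P$ lifts to a generic point of $Y$, with

$$N_{D'}^{(1)}(P)=0,\qquad N_{E'}^{(1)}(P)\le N_E^{(1)}(P).$$

**Comparison of canonical classes.** We claim that

$$K_Y+D'+E'-\mu^*(K_X+D+E)\quad\text{has a nonzero section.}\tag{8}$$

Put $N=\dim X$ and $n=\dim Y$. There is a locally split exact sequence

$$0\to\Omega_{F/\mathbb C}\otimes_F\mathcal O_Y\to\Omega_{Y/\mathbb C}(\log(D'+E'))\to\Omega_{Y/F}(\log(D'+E'))\to0.$$

Pull back logarithmic $N$-forms from $X$, and pass to the top quotient of the induced filtration on the $N$-th exterior power. This gives a map

$$\mu^*\Omega_X^N(\log(D+E))\longrightarrow\bigwedge\nolimits^{N-n}\Omega_{F/\mathbb C}\otimes_F\Omega_{Y/F}^n(\log(D'+E')).$$

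At the generic point, $\mu^*\Omega_X$ injects into $\Omega_{Y/\mathbb C}$, because $\mathbb C(X)\subset F(Y)$. It surjects onto $\Omega_{Y/F}$, because $F$ and $\mathbb C(X)$ generate $F(Y)$. The displayed map is therefore nonzero. Composing with a suitable linear functional on $\bigwedge^{N-n}\Omega_{F/\mathbb C}$ proves (8).

Now (8) and Theorem 11 give

$$h_{K_X+D+E}(P)\le h_{K_Y+D'+E'}(P)\le N_{E'}^{(1)}(P)\le N_E^{(1)}(P).$$

This contradicts (7).

**The stated error term.** We always have $g(C)+1+\#f^{-1}D\le\chi_D(f)+3$. So (2) follows, with a larger $c$, whenever $\chi_D(f)+\deg(pf)^*\mathcal M\ge1$.

Otherwise $pf$ is constant, and $(C,f^{-1}D)$ is either an unmarked elliptic curve or $\mathbb P^1$ with at most two marked points. In both cases $C$ has self-maps $\psi$ of arbitrarily large degree under which the marked set is its own preimage. Apply the inequality just proved to $f\circ\psi$, divide by $\deg\psi$, and let the degree tend to infinity. This proves (2) in the remaining case. ∎

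## 7. Proofs of the corollaries

**Corollary 2.** Choose a smooth projective model $X\to B$ on which the closure of $D+E$ is snc. The class $K_X$ restricts to $K_V$. Apply Theorem 1 with $T=B$ and divide by $[K(P):K]$. The term $\deg(pf)^*\mathcal M$ becomes a constant.

Changing the model changes heights and counting functions by $O(1)$, and any two ample heights are comparable. For $(D,S)$-integral $K$-points, both $d(P)$ and $N_D^{(1)}(P)$ are bounded, which gives (1). ∎

**Corollary 3.** By Kodaira's lemma on the generic fibre, there are positive integers $m,m'$ such that

$$m(K_X+D)+m'p^*\mathcal M-\mathcal H$$

has a nonzero section. This class has nonnegative degree on every curve not contained in the zero locus of that section. Apply Theorem 1 with $E=0$ and $\varepsilon=1/(2m)$, and absorb the $\varepsilon$-term. ∎

**Corollary 4.** Take a sequence of blow-ups $\sigma:V\to A$ with smooth centres that principalizes $W$ and makes the strict transform $E'$ of $E$ snc. The class $K_V$ is represented by an effective divisor containing every exceptional divisor. For some $m\ge1$ we therefore have

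$$\sigma^{-1}W\le mK_V,\qquad \sigma^*E\le(K_V+E')+(m-1)K_V.$$

Apply Corollary 2 on $V$ with $D=0$, once with the zero divisor and once with $E'$. Outside a proper closed subset, an ample height on $V$ is $O(1+h\circ\sigma)$, and $N^{(1)}_{E'}\le N^{(1)}_E\circ\sigma+O(1)$. Both inequalities follow after rescaling $\varepsilon$. ∎
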